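\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{xspace}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\NP}{$\mathsf{NP}$}
\newcommand{\kcen}{$k$-$\mathsf{center}$\xspace}
\newcommand{\kdiam}{$\mathsf{Max}$-$k$-$\mathsf{Diameter}$\xspace}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}

\title{\bf Breaking the Factor 2 for Euclidean $k$-Center\\ with Few Extra Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

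\begin{document}
\maketitle

\begin{abstract}
The Euclidean \kcen problem asks for $k$ balls of the smallest common radius that cover a given finite subset of $\R^d$.\vspace{0.1cm}

A greedy algorithm achieves factor 2 in every metric space (Gonzalez [TCS'85]; Hochbaum and Shmoys [JACM'86]), and the Euclidean problem is \NP-hard to approximate within 1.822 (Feder and Greene [STOC'88]). Whether Euclidean geometry allows a factor below 2 is a question from the same period. In high dimension, a packing argument gives $\sqrt3$, but it doubles the number of clusters.\vspace{0.1cm}

We prove that an arbitrarily small fraction of extra clusters suffices. For every $\eta>0$ there is an $\eps>0$, independent of $k$ and $d$, and a randomized polynomial time algorithm that covers the input by at most $(1+\eta)k$ balls whose radius is at most $2-\eps$ times the optimal radius for $k$ balls. For small $\eta$, the same task is \NP-hard in the $\ell_1$ and $\ell_\infty$ metrics.\vspace{0.1cm}

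The algorithm rests on a dimension-free rounding theorem: every fractional cover by Euclidean unit balls of total weight $K$ can be rounded to a cover by $(1+\eta)K$ balls of radius $2-\eps$.
\end{abstract}

\section{Introduction}\label{sec:intro}

The \kcen and \kdiam problems are the two basic min-max clustering objectives. Both split a pointset into $k$ clusters. The first minimizes the largest radius of a cluster, and the second minimizes the largest diameter. Both have simple 2-approximation algorithms in every metric space \cite{Gon85,HS86}, and this factor is optimal in the $\ell_1$ and $\ell_\infty$ metrics unless $\mathsf P=\mathsf{NP}$ \cite{FG88}.

For the Euclidean metric, Feder and Greene \cite{FG88} obtained hardness factors of only 1.822 for \kcen and 1.969 for \kdiam. Recent accounts still give 2 as the best polynomial time factor for Euclidean \kcen \cite{BFM22,BBC26}. Fleischmann, Karlov, Karthik C.\,S., Padaki and Zharkov \cite{FKKPZ23}, whose paper is our starting point, remark that both gaps have lasted for decades and that techniques for narrowing them are lacking. They go on to study \kdiam for fixed $k$.

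Euclidean \kcen becomes much easier when one of its parameters is bounded. For fixed $k$, coresets give an approximation scheme \cite{BHI02}. For fixed $d$, the shifting technique covers the input by $(1+\eta)k$ balls of optimal radius \cite{HM85}. Neither method runs in polynomial time when $k$ and $d$ both grow.

In that regime, geometry is known to help if many extra clusters are allowed. A unit ball cannot contain three points at pairwise distance greater than $\sqrt3$, a fact that underlies the Euclidean $k$-supplier algorithm of \cite{NSS20}. A maximal $\sqrt3$-separated set therefore gives factor $\sqrt3$ with $2k$ clusters. This argument does not give fewer than $2k$ clusters at any radius below 2, because one optimal cluster can contain two antipodal points.

\begin{center}\emph{Can the factor 2 be beaten in Euclidean spaces of arbitrary dimension\\ while keeping the number of clusters close to $k$?}\end{center}

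\subsection{Our Results}

We show that the answer for \kcen is yes. Write $\OPT_k(P)$ for the optimal radius.

\begin{theorem}[formalized in Theorem~\ref{thm:main}]\label{thm:intro-main}
For every $\eta>0$ there are a constant $\eps>0$ and a randomized polynomial time algorithm that, given $k$, $d$ and a finite set $P\subset\R^d$, covers $P$ by at most $(1+\eta)k$ balls of radius $(2-\eps)\OPT_k(P)$.
\end{theorem}

We know of no earlier algorithm with a constant factor below 2 in unbounded dimension when $\eta$ is small. The extra clusters can be traded for outliers: $k$ balls of the same radius cover a $1-\eta$ fraction of the points (Corollary~\ref{cor:outliers}).

Theorem~\ref{thm:intro-main} also restricts hardness proofs. Reductions from the gap versions of vertex cover or set cover typically remain sound when the number of clusters grows by a small constant factor. One such reduction shows that the factor 2 is optimal in $\ell_1$ and $\ell_\infty$ (Theorem~\ref{thm:l1}). Unless \NP\ has efficient randomized algorithms, no reduction with a fixed gap in $k$ can show this in $\ell_2$.

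The heart of the proof is a geometric statement about fractional covers.

\begin{theorem}[formalized in Theorem~\ref{thm:rounding}]\label{thm:intro-rounding}
For every $\eta>0$ there is an $\eps>0$ such that the following holds in every dimension. If a finite set has a fractional cover of weight $K$ by Euclidean unit balls, then it can be covered by $(1+\eta)K$ balls of radius $2-\eps$.
\end{theorem}

At radius exactly 2, the usual packing argument gives $K$ balls in any metric space. Theorem~\ref{thm:intro-rounding} says that in Euclidean space this bound is stable under a small decrease of the radius, uniformly in the dimension. The opposite end of the trade-off, with radius close to 1 and more balls, is studied for Hamming space in \cite{AHMW26}. Dimension-free bicriteria algorithms for Euclidean $k$-means appear in \cite{MMSW16}.

Our results fall short of closing the gaps in \cite{FG88}. We do not obtain factor $2-\eps$ with exactly $k$ balls and no outliers, and we prove no new bound for Euclidean \kdiam. The constant is also very small: our proof gives $\eps=\exp(-O(\eta^{-10}\log(1/\eta)))$. Table~\ref{table} compares the bounds.

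\begin{table}[h]
\centering\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|}
\hline
Metric & Number of Clusters & Polynomial Time Approximation Factor\\\hline
$\ell_1,\ \ell_\infty$ & $(1+\eta)k$, $\eta$ small & $\mathbf 2$ \cite{Gon85}, optimal by Theorem~\ref{thm:l1}\\\hline
$\ell_2$ & $k$ & $\mathbf 2$ \cite{Gon85}\\\hline
$\ell_2$ & $2k$ & $\mathbf{\sqrt3}$ (packing argument)\\\hline
$\ell_2$ & $(1+\eta)k$, any $\eta>0$ & $\mathbf{2}-\boldsymbol{\eps}$ [This Paper]\\\hline
\end{tabular}
\caption{Approximating \kcen when $k$ and $d$ are part of the input}\label{table}
\end{table}

\subsection{Our Techniques}

\paragraph{Where the factor 2 is lost.}
View a fractional cover as a measure $\mu$ on centers that gives mass at least 1 to the unit ball around each input point. The standard rounding picks an uncovered point $p$, opens the ball of radius 2 around it, and pays with the mass in $B(p,1)$. With radius $2-\eps$, it may miss a point $q$ that shares a center $c$ with $p$. Then $c$ is almost the midpoint of $p$ and $q$. The point $q$ still needs to be covered, and some of its mass has been used. If the directions to all such $q$ lie well inside a halfspace, a small shift of the ball covers them. The problem is that every point may be surrounded by such directions.

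\paragraph{Warm up: few points per cluster.}
Suppose that each point has boundedly many neighbors within distance 2. Then, for a Gaussian vector $g$, few points have a neighbor in a direction almost orthogonal to $g$. Give each of these its own ball, and process the others in decreasing order of $\ip gp$. The remaining neighbors of the current point always lie well inside a halfspace. This fails when clusters are large, since even a tiny fraction of the points can far outnumber the clusters.

\paragraph{Heavy and light centers.}
The measure $\mu$ has only $O_\eta(K)$ approximate atoms, which we call \emph{sites}. The rest of the mass is \emph{light}, and we spend it without precautions. A point that loses much light mass must be near many picked points, and such points can be covered cheaply at the end. So a point is \emph{safe} to pick unless it is surrounded by sites that have uncovered points on their far sides.

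\paragraph{Rigidity and seeding.}
An unsafe point is almost the circumcenter of the sites that surround it, so these sites determine it. Hence, if many separated unsafe points lie around one site, they involve many different other sites. We open \emph{seed} balls at a tiny random fraction of the sites. Each point then becomes safe with a tiny probability, and these events are independent for nearly all pairs of points that compete for the same mass. When clusters are large, this produces far more safe picks than there were seeds, and we take them in one batch, in the manner of R\"odl's nibble \cite{Rod85}. We repeat until clusters are small and then finish as in the warm up.

\paragraph{Barriers.}
Section~\ref{sec:barriers} shows that our algorithm has no analogue in $\ell_1$ or $\ell_\infty$, and that Theorem~\ref{thm:intro-rounding} requires $\eps=O(\eta^2)$.

\subsection{Open Problems}

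\begin{itemize}
\item Is there a $(2-\eps)$-approximation with exactly $k$ balls in every dimension? By Theorem~\ref{thm:polygon}, its analysis would need a stronger lower bound than the fractional cover.
\item Does Theorem~\ref{thm:intro-main} hold for Euclidean \kdiam? Our proof uses that a ball has only one point antipodal to a given one. In a regular simplex, every pair of vertices attains the diameter.
\item Can $\eps$ be taken polynomial in $\eta$?
\end{itemize}

\subsection{Organization of the Paper}

Section~\ref{sec:prelim} collects notation and geometric facts. Section~\ref{sec:framework} describes the rounding algorithm. Sections~\ref{sec:large} and~\ref{sec:small} treat the two cases that arise when it finds no safe point. Section~\ref{sec:main} proves the main theorems, and Section~\ref{sec:barriers} gives the barriers.

\section{Preliminaries}\label{sec:prelim}

Norms are Euclidean unless stated otherwise, and $B(x,R)$ is the closed ball of radius $R$ around $x$. A set is \emph{$t$-separated} if its distinct points are at distance greater than $t$. As is customary in computational geometry, algorithms may use real arithmetic, and we allow them to draw Gaussian samples. Our algorithms always return a correct answer; only their running time is random.

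\subsection{Radius Objective}

\begin{definition}[\kcen problem]
For a finite nonempty $P\subset\R^d$, let $\OPT_k(P)$ be the least $R$ such that $P$ is covered by $k$ balls of radius $R$, centered anywhere in $\R^d$.
\end{definition}

\begin{definition}[fractional cover]
A \emph{fractional cover} of $P$ is a finitely supported nonnegative measure $\mu$ on $\R^d$ with $\mu(B(p,1))\ge1$ for all $p\in P$. Its \emph{weight} is $K=\mu(\R^d)$. The points of $\supp\mu$ are its \emph{centers}.
\end{definition}

\begin{lemma}[coresets \cite{BHI02,BC03}]\label{lem:coreset}
Let $0<\gamma<1$, and let $C\subset\R^d$ be a finite nonempty set contained in a ball of radius $R$. Then $C$ has a subset of size $O(1/\gamma)$ whose smallest enclosing ball is centered within distance $(1+\gamma)R$ of every point of $C$.
\end{lemma}

\subsection{Euclidean Balls}

\begin{lemma}[midpoints]\label{lem:midpoint}
Let $0<r<1$. If $p,q\in B(c,1)$ and $\norm{p-q}>2-r^2/4$, then $\norm{c-\frac{p+q}2}<r/2$.
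\end{lemma}
\begin{proof}
By the parallelogram law, $\norm{c-\frac{p+q}2}^2\le 1-\frac14\norm{p-q}^2<1-(1-r^2/8)^2\le r^2/4$.
\end{proof}

\begin{lemma}[packing]\label{lem:packing}
A ball of radius $1.05$ contains at most two points of a $1.9$-separated set.
\end{lemma}
\begin{proof}
For $x_1,x_2,x_3\in B(c,1.05)$ we have $\sum_{i<j}\norm{x_i-x_j}^2\le3\sum_i\norm{x_i-c}^2\le 9\cdot1.05^2<3\cdot 1.9^2$.
\end{proof}

The next proof uses Bang's choice of signs from the plank problem \cite{Ban51}.

\begin{lemma}[grouping]\label{lem:grouping}
Let $R\ge1$ and let $T$ be a positive integer. Among any $2T$ points of $B(o,R)$ there are $T$ that lie in a ball of radius $R-\frac1{16T^2}$. For fixed $T$, this ball can be found in polynomial time.
\end{lemma}
\begin{proof}
Write the points as $o+\ell_iu_i$ with $\norm{u_i}=1$ and $0\le\ell_i\le R$. Choose signs $\sigma_i$ that maximize the norm of $w=\sum_i\sigma_iu_i$. Flipping one sign does not increase the norm, so $\sigma_i\ip{u_i}w\ge1$ for all $i$. After negating all signs if necessary, at least $T$ of them are positive.

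Put $u=w/\norm w$ and $t=1/(4T)$. Since $\norm w\le2T$, each index with $\sigma_i=1$ satisfies $\ip{u_i}u\ge2t$. If $\ell_i\ge1/2$, then
\[
\norm{\ell_iu_i-tu}^2\le\ell_i^2-4\ell_it^2+t^2\le\ell_i^2-2\ell_it^2\le(\ell_i-t^2)^2 .
\]
If $\ell_i<1/2$, then $\norm{\ell_iu_i-tu}\le3/4\le R-t^2$. So $B(o+tu,R-t^2)$ contains these points.
\end{proof}

\subsection{Parameters}

Throughout Sections~\ref{sec:framework}--\ref{sec:main}, $1/\eta$ is an integer and $\eta\le1/12$. Define, in this order,
\begin{align*}
&a=\frac{\eta^4}4,\qquad T_0=\frac1{\eta^{2}},\qquad T_1=\frac1{a\eta},\qquad \Lambda=2T_1,\\
&\rho=\frac{a\eta^3}2,\qquad \theta=\frac{\rho^\Lambda}{\Lambda^2},\qquad M=2T_1\Big(1+\frac{2\Lambda}\theta\Big)^\Lambda,\qquad T_2=\frac{2M}\eta,\\
&\delta=\frac1{8T_2^2},\qquad s=\frac{\delta^2}4,\qquad m=\frac s4,\qquad r=\frac{m^2}{16},\qquad \eps=\frac{r^2m}{32}.
\end{align*}
These depend only on $\eta$, and $\log(1/\eps)=O(\eta^{-10}\log(1/\eta))$. The numbers $T_0\le T_1\le T_2$, $\Lambda$ and $M$ are integers. We will use the following consequences freely:
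\[
M\ge\rho^{-\Lambda},\qquad \eps\le r,\qquad 12r\le m\le s\le\tfrac1{100},\qquad \frac1{16T_j^2}\ge4s\quad(j=0,1,2).
\]
In particular, Lemma~\ref{lem:grouping} with $T=T_j$ reduces the radius by at least $4s$.

\section{Sites and Safe Points}\label{sec:framework}

Fix $P$ and a fractional cover $\mu$ of weight $K$. The algorithm \emph{opens} balls of radius $2-\eps$, and a point is \emph{covered} once it lies in an opened ball. It also \emph{defers} some points, which are covered at the very end. A point of $P$ is \emph{active} if it is neither covered nor deferred. The set of active points only shrinks.

\subsection{Sites}

\begin{definition}[sites, heavy and light centers]
Let $Z$ be a maximal $2r$-separated subset of $\{c\in\supp\mu:\mu(B(c,r))\ge a\}$. Its elements are called \emph{sites}. A center is \emph{heavy} if it is within distance $2r$ of a site, and \emph{light} otherwise.
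\end{definition}

The balls $B(z,r)$ for $z\in Z$ are disjoint, so $|Z|\le K/a$. By maximality, $\mu(B(c,r))<a$ for every light center $c$.

\begin{definition}[far and opposite points]
Points $p,q\in P$ are \emph{far} if $\norm{p-q}>2-r^2/4$. They are \emph{opposite across} a site $z$ if they are far, $\norm{p-q}\le2$, and $\norm{z-\frac{p+q}2}\le3r$.
\end{definition}

If $p$ and $q$ are opposite across $z$, then
\begin{equation}\label{eq:opposite}
\norm{p-z},\ \norm{q-z}\in[1-4r,\,1+4r]\qquad\text{and}\qquad\norm{p+q-2z}\le6r.
\end{equation}

\begin{lemma}\label{lem:shared}
Let $p,q\in P$ be far. The light centers in $B(p,1)\cap B(q,1)$ have total mass less than $a$. If this intersection contains a heavy center, then $p$ and $q$ are opposite across some site.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:midpoint}, the intersection lies within $r/2$ of $\frac{p+q}2$. If it contains a light center $c$, then it lies in $B(c,r)$, which has mass less than $a$. If it contains a heavy center, then $\norm{p-q}\le2$ and some site is within $2r+r/2$ of $\frac{p+q}2$.
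\end{proof}

\subsection{Safe Points}

\begin{definition}[safe point]
For $p\in P$, let $A(p)$ be the set of sites across which $p$ is opposite to some currently active point. We call $p$ \emph{safe} if $A(p)$ is empty or $p$ is at distance at least $m$ from $\conv A(p)$.
\end{definition}

The point $p$ itself need not be active. Since $A(p)$ only shrinks, a safe point stays safe.

\begin{lemma}\label{lem:safe}
If $p$ is safe, then one ball of radius $2-\eps$ contains every point of $P$ that is not far from $p$, together with every active point that is opposite to $p$ across some site.
\end{lemma}
\begin{proof}
Choose a unit vector $u$ with $\ip{z-p}u\ge m$ for all $z\in A(p)$. If $A(p)\neq\emptyset$, the direction from $p$ to the nearest point of $\conv A(p)$ works. Put $t=r^2/8$ and center the ball at $p+tu$.

A point that is not far from $p$ is within $2-2t+t\le2-\eps$ of $p+tu$. If $q$ is active and opposite to $p$ across $z$, then $z\in A(p)$, and \eqref{eq:opposite} gives $\ip{q-p}u\ge2m-6r\ge m$. Hence
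\[
\norm{q-p-tu}^2\le4-2tm+t^2\le4-tm\le(2-tm/4)^2=(2-\eps)^2.\qedhere
\]
\end{proof}

\begin{lemma}[rigidity]\label{lem:rigid}
If $q\in P$ is not safe and $q'\in P$ satisfies $A(q')=A(q)$, then $\norm{q-q'}\le3m$.
\end{lemma}
\begin{proof}
Take a convex combination $w=\sum_{z\in A(q)}\lambda_zz$ with $\norm{w-q}<m$, and let $x=\norm{q-q'}$. By \eqref{eq:opposite},
\[
m^2=16r\ \ge\ \sum_z\lambda_z\big(\norm{q'-z}^2-\norm{q-z}^2\big)=x^2+2\ip{q'-q}{q-w}\ \ge\ x^2-2mx.
\]
Thus $x\le(1+\sqrt2)m$.
\end{proof}

We pay for most balls with the mass of $\mu$. Initially every center is \emph{unspent}.

\begin{definition}[promotion]
To \emph{promote} a safe point $p$ is to do the following.
\begin{enumerate}
\item Declare $p$ a \emph{head} and open the ball of Lemma~\ref{lem:safe}.
\item Declare every unspent center in $B(p,1)$ \emph{spent}, with \emph{owner} $p$.
\item Defer every point $q$ that is still active and has more than $\eta$ spent mass in $B(q,1)$.
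\end{enumerate}
\end{definition}

Centers are spent and points are deferred only through promotions. So between promotions, every active point $q$ has at least $1-\eta$ unspent mass in $B(q,1)$.

\begin{lemma}\label{lem:invariant}
At the moment a point $q$ is deferred, it is far from every head, and every spent center in $B(q,1)$ is light.
\end{lemma}
\begin{proof}
Let $p$ be any head at that moment. The point $q$ was active when $p$ was promoted, and the ball opened for $p$ missed it. By Lemma~\ref{lem:safe}, $q$ is far from $p$ and is not opposite to $p$ across any site. By Lemma~\ref{lem:shared}, $B(p,1)\cap B(q,1)$ contains no heavy center.
\end{proof}

\subsection{Thinning the Sites}

Call the points of $P$, and the points $\frac{c+v}2$ with $c\in\supp\mu$ and $v\in Z$, \emph{test points}.

\begin{lemma}\label{lem:thin}
By opening at most $\eta K$ balls, we can find $Z'\subseteq Z$ such that every test point has fewer than $\Lambda$ sites of $Z'$ within distance $1+5r$, and from then on $A(p)\subseteq Z'$ and $|A(p)|<\Lambda$ for every $p\in P$.
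\end{lemma}
\begin{proof}
Start with $Z'=Z$. Suppose that a test point has $\Lambda=2T_1$ sites of $Z'$ within distance $1+5r$. By Lemma~\ref{lem:grouping}, $T_1$ of them lie in a ball of radius $1+5r-4s$. Open the concentric ball, remove these $T_1$ sites from $Z'$, and repeat. This opens at most $|Z|/T_1\le\eta K$ balls.

Since $2+9r-4s\le2-\eps$, every point within $1+4r$ of a removed site is covered. By \eqref{eq:opposite}, a removed site never again belongs to any $A(p)$. Finally, all sites of $A(p)$ are within $1+4r$ of the test point $p$, so $|A(p)|<\Lambda$.
\end{proof}

\subsection{The Algorithm}

When no active point is safe, we measure the size of the remaining instance as follows.

\begin{definition}[layers]
For $i=1,\dots,M$, let $N_i$ be a maximal $1.9$-separated subset of the active points that are at distance greater than $s$ from every point of $N_1\cup\dots\cup N_{i-1}$. Put $Y=N_1\cup\dots\cup N_M$. The layer $N_i$ is \emph{large} if $|N_i|>\eta K$, and \emph{small} otherwise.
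\end{definition}

The layers are disjoint and $Y$ is $s$-separated. By Lemma~\ref{lem:packing},
\begin{equation}\label{eq:spread}
|Y\cap B(x,1.05)|\le2M\qquad\text{for all }x\in\R^d.
\end{equation}
Consequently $|Y|\le\sum_{y\in Y}\mu(B(y,1))\le2MK$.

The rounding algorithm has three stages.
\begin{enumerate}
\item Thin the sites (Lemma~\ref{lem:thin}).
\item While there is an active point:
\begin{enumerate}
\item if some active point is safe, promote it;
\item otherwise compute the layers, and if all are large, perform a seeding round (Lemma~\ref{lem:large});
\item if instead some layer is small, prepare a sweep (Lemma~\ref{lem:small}).
\end{enumerate}
\item Cover the deferred points (Lemma~\ref{lem:deferred}).
\end{enumerate}

\section{Rounding When All Layers Are Large}\label{sec:large}

\begin{lemma}[seeding round]\label{lem:large}
Suppose that no active point is safe and all layers are large. In expected polynomial time we can find $S\subseteq Z$ and $X\subseteq Y$ with the following properties.
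\begin{itemize}
\item After a ball is opened at each site of $S$, every point of $X$ is safe.
\item The unspent mass in $\bigcup_{p\in X}B(p,1)$ is greater than $(1-6\eta)(|S|+|X|)$.
\end{itemize}
\end{lemma}

The round opens the balls at $S$ and then promotes every point of $X$, one at a time, whether or not that point is still active. In the rest of this section, the sets $A(\cdot)$ and the unspent mass refer to the start of the round. We first choose, for most $p\in Y$, a few sites whose balls would make $p$ safe.

\begin{lemma}\label{lem:keys}
Under the hypotheses of Lemma~\ref{lem:large}, we can compute $Y'\subseteq Y$ with $|Y'|\ge\eta MK/2$, and sets $V(p)\subseteq Z$ of size at most $\Lambda$ for $p\in Y'$, such that:
\begin{enumerate}
\item[(i)] opening a ball at every site of $V(p)$ makes $p$ safe;
\item[(ii)] for every $p\in Y'$ and every center $c$, at most $\rho^\Lambda M$ points $p'\in Y'\cap B(c,1)$ satisfy $V(p')\cap V(p)\ne\emptyset$.
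\end{enumerate}
\end{lemma}
\begin{proof}
For a site $z$, let $Y_z=\{p\in Y:z\in A(p)\}$. By \eqref{eq:opposite} and \eqref{eq:spread}, $|Y_z|\le2M$. For each $p\in Y_z$, fix an active point $q(p,z)$ opposite to $p$ across $z$. By hypothesis, $q(p,z)$ is not safe.

Call a site $v$ \emph{frequent for $z$} if $v\in A(q(p,z))$ for more than $\theta M$ points $p\in Y_z$. Each set $A(q(p,z))$ has fewer than $\Lambda$ elements, so at most $2\Lambda/\theta$ sites are frequent for $z$. Call $p\in Y_z$ \emph{exceptional for $z$} if every site of $A(q(p,z))$ is frequent for $z$.

The map $p\mapsto A(q(p,z))$ is injective on $Y_z$. Indeed, if $p$ and $p'$ have the same image, then Lemma~\ref{lem:rigid} and \eqref{eq:opposite} give
\[
\norm{p-p'}\le\norm{q(p,z)-q(p',z)}+12r\le3m+12r\le s,
\]
and $Y$ is $s$-separated. So the number of points exceptional for $z$ is at most the number of sets of at most $\Lambda$ frequent sites, which is at most $(1+2\Lambda/\theta)^\Lambda=M/(2T_1)$.

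Let $Y'$ consist of the points of $Y$ that are exceptional for no site. Since all layers are large,
\[
|Y'|\ge\eta MK-\frac Ka\cdot\frac M{2T_1}=\frac{\eta MK}2.
\]
For $p\in Y'$ and $z\in A(p)$, choose $v(p,z)\in A(q(p,z))$ that is not frequent for $z$. Put $V(p)=\{v(p,z):z\in A(p)\}$.

We prove (i). Let $z\in A(p)$. By \eqref{eq:opposite}, every point opposite to $p$ across $z$ is within $12r$ of $q(p,z)$, and hence within $1+16r$ of $v(p,z)$. The ball at $v(p,z)$ covers all these points. Once this is done for each $z\in A(p)$, no active point is opposite to $p$, so $p$ is safe.

We prove (ii). Fix $v\in V(p)$. Suppose that $p'\in Y'\cap B(c,1)$ and $v=v(p',z')$ for some $z'\in A(p')$, and write $q'=q(p',z')$. Then
\[
\Big\lVert z'-\frac{c+v}2\Big\rVert\le\Big\lVert z'-\frac{p'+q'}2\Big\rVert+\frac{\norm{p'-c}+\norm{q'-v}}2\le3r+\frac{2+4r}2=1+5r.
\]
The point $\frac{c+v}2$ is a test point and $z'\in Z'$, so Lemma~\ref{lem:thin} leaves fewer than $\Lambda$ choices for $z'$. For each choice there are at most $\theta M$ choices for $p'$, because $v$ is not frequent for $z'$. Summing over $v\in V(p)$ gives at most $\Lambda^2\theta M=\rho^\Lambda M$ points.
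\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:large}]
Put each site in $S$ independently with probability $\rho$. Then put each $p\in Y'$ with $V(p)\subseteq S$ in $X$ independently with probability $\frac\eta M\rho^{-|V(p)|}$. This is at most 1 because $M\ge\rho^{-\Lambda}$. The first property always holds, by Lemma~\ref{lem:keys}(i).

For distinct $p,p'\in Y'$ we have
\[
\Pr[p\in X]=\frac\eta M,\qquad\Pr[p,p'\in X]=\Big(\frac\eta M\Big)^2\rho^{-|V(p)\cap V(p')|}.
\]
It follows that
\begin{equation}\label{eq:sizes}
\E|X|\ge\frac{\eta^2K}2,\qquad\E|S|\le\frac{\rho K}a=\frac{\eta^3K}2\le\eta\,\E|X|.
\end{equation}
Moreover, for every $p\in Y'$ and every center $c$, \eqref{eq:spread} and Lemma~\ref{lem:keys}(ii) give
\begin{equation}\label{eq:pairs}
\sum_{p'\in Y'\cap B(c,1),\ p'\ne p}\Pr[p,p'\in X]\le\Big(\frac\eta M\Big)^2\big(2M+\rho^{-\Lambda}\cdot\rho^\Lambda M\big)=3\eta\Pr[p\in X].
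\end{equation}

Let $F$ be the unspent mass in $\bigcup_{p\in X}B(p,1)$. Each $p\in Y'$ is active, so we can fix a measure $\mu_p\le\mu$ of total mass $1-\eta$ supported on the unspent centers in $B(p,1)$. Counting only the centers that are within distance 1 of exactly one point of $X$, we get
\[
F\ \ge\ \sum_{p\in X}\Big(1-\eta-\sum_{p'\in X\setminus\{p\}}\mu_p(B(p',1))\Big).
\]
Multiply \eqref{eq:pairs} by $\mu_p(\{c\})$ and sum over $c$ and $p$. This bounds the expectation of the double sum by $3\eta\,\E|X|$, so $\E F\ge(1-4\eta)\E|X|$.

Put $D=F-(1-6\eta)(|S|+|X|)$. By \eqref{eq:sizes},
\[
\E D\ \ge\ \big(1-4\eta-(1-6\eta)(1+\eta)\big)\E|X|\ \ge\ \eta\,\E|X|\ \ge\ \frac{\eta^3K}2.
\]
Since $D\le K$ always, $\Pr[D>0]\ge\eta^3/2$. We resample $S$ and $X$ until $D>0$.
\end{proof}

\section{Rounding When Some Layer Is Small}\label{sec:small}

\begin{lemma}[sweep]\label{lem:small}
Suppose that some layer is small. In expected polynomial time we can open at most $3\eta K$ balls so that, at every later time, either no point is active or some active point is safe.
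\end{lemma}
\begin{proof}
We open three groups of balls, each of size at most $\eta K$.

First, open a ball at each point of a small layer. By the maximality of that layer, every point that remains active is within $s$ of $Y$. We will delete a point from $Y$ only when its whole $s$-neighborhood is covered, so this property will persist.

Second, suppose that some $y\in Y$ has $2T_2$ points of $Y$ within distance $2+2s$. By Lemma~\ref{lem:grouping}, $T_2$ of them lie in a ball of radius $2-2s$. Open the concentric ball, which covers their $s$-neighborhoods, delete them from $Y$, and repeat. This opens at most $2MK/T_2=\eta K$ balls. For each remaining $y\in Y$, fix the set
\[
\Gamma(y)=\{y'\in Y:1\le\norm{y'-y}\le2+2s\},
\]
which has fewer than $2T_2$ elements.

Third, draw a standard Gaussian vector $g\in\R^d$. Let $g_y$ be its orthogonal projection onto the span of $\{y'-y:y'\in\Gamma(y)\}$. Call $y$ \emph{good} if
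\[
\norm{g_y}\le1/\delta\qquad\text{and}\qquad|\ip g{y'-y}|\ge\delta\quad\text{for all }y'\in\Gamma(y).
\]
We have $\E\norm{g_y}^2\le2T_2$, and each $\ip g{y'-y}$ is Gaussian with variance at least 1. By Markov's inequality and a union bound, $y$ fails to be good with probability at most $2T_2\delta^2+2T_2\delta\le4T_2\delta$. The expected number of failures is at most $2MK\cdot4T_2\delta=\eta K/2$. Resample $g$ until there are at most $\eta K$ failures. Open a ball at each of them and delete them from $Y$.

Now assign to each active point $p$ a good point $y(p)\in Y$ within distance $s$. At any later time at which active points remain, let $p$ be one that maximizes $\ip g{y(p)}$, and write $y=y(p)$. We claim that $p$ is safe.

This is clear if $A(p)=\emptyset$. Otherwise, let $z\in A(p)$, let $q$ be an active point opposite to $p$ across $z$, and put $y'=y(q)$. Then $y'\in\Gamma(y)$. Since $y$ is good, the choice of $p$ gives
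\[
\ip{g_y}{y'-y}=\ip g{y'-y}\le-\delta.
\]
The unit vector $u=-g_y/\norm{g_y}$, which does not depend on $z$, therefore satisfies $\ip u{y'-y}\ge\delta^2=4s$. Hence
\[
\ip u{z-p}\ \ge\ \tfrac12\ip u{q-p}-3r\ \ge\ \tfrac12(4s-2s)-3r\ \ge\ m.
\]
This holds for every $z\in A(p)$, so $p$ is at distance at least $m$ from $\conv A(p)$.
\end{proof}

\section{Approximation in the $\ell_2$-metric}\label{sec:main}

It remains to cover the deferred points and add up the costs.

\begin{lemma}\label{lem:deferred}
If Stage 2 creates at most $2K$ heads, then the deferred points can be covered in polynomial time by at most $2\eta K$ balls of radius $2-\eps$.
\end{lemma}
\begin{proof}
For a deferred point $q$, let $C_q$ be the set of spent centers in $B(q,1)$ at the moment $q$ was deferred. Then $\mu(C_q)>\eta$. By Lemma~\ref{lem:invariant}, these centers are light and their owners are far from $q$. This has two consequences.
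\begin{itemize}
\item By Lemma~\ref{lem:shared}, each head owns less than $a$ of the mass of $C_q$. So at least $\eta/a$ heads are within distance 2 of $q$.
\item If $c\in C_q$ has owner $p$, then $\norm{q-(2c-p)}<r$ by Lemma~\ref{lem:midpoint}. So $C_q$ and $C_{q'}$ are disjoint whenever $\norm{q-q'}>2r$.
\end{itemize}
Let $Q$ be a maximal $2r$-separated set of deferred points. By the second item, $|Q|\le K/\eta$. It suffices to cover the $2r$-neighborhood of each point of $Q$.

Suppose that some head has $2T_0$ points of $Q$ within distance 2. By Lemma~\ref{lem:grouping}, $T_0$ of them lie in a ball of radius $2-4s$. Open the concentric ball, which covers their $2r$-neighborhoods, delete them from $Q$, and repeat. This opens at most $K/(\eta T_0)=\eta K$ balls.

When this stops, count the pairs of a head and a remaining point of $Q$ at distance at most 2. By the first item, $|Q|\cdot\eta/a\le2K\cdot2T_0$, so $|Q|\le4aK/\eta^3=\eta K$. Open a ball at each remaining point.
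\end{proof}

\begin{theorem}[rounding in the $\ell_2$-metric]\label{thm:rounding}
Let $\eta$ and $\eps$ be as in Section~\ref{sec:prelim}. Given a finite $P\subset\R^d$ and a fractional cover $\mu$ of weight $K$, we can compute a cover of $P$ by at most $(1+18\eta)K$ balls of radius $2-\eps$. For fixed $\eta$, the expected running time is polynomial in $|P|$, $d$ and $|\supp\mu|$.
\end{theorem}
\begin{proof}
Run the algorithm of Section~\ref{sec:framework}. By Lemma~\ref{lem:small}, step 2(c) is executed at most once. Each execution of step 2(a) opens one ball and spends at least $1-\eta$ new mass. By Lemma~\ref{lem:large}, each execution of step 2(b) spends new mass greater than $1-6\eta$ times the number of balls it opens.

Both steps spend at least one new center, so Stage 2 has at most $|\supp\mu|+1$ iterations. No center is spent twice, so steps 2(a) and 2(b) together open at most
\[
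\frac K{1-6\eta}\le(1+12\eta)K\le2K
\]
balls. In particular there are at most $2K$ heads, and Lemma~\ref{lem:deferred} applies.

After Stage 2 every point is covered or deferred, so after Stage 3 every point is covered. Stage 1, step 2(c) and Stage 3 open at most $\eta K$, $3\eta K$ and $2\eta K$ balls respectively. The total is at most $(1+18\eta)K$.
\end{proof}

\begin{theorem}[\kcen in the $\ell_2$-metric]\label{thm:main}
Let $\eta$ and $\eps$ be as in Section~\ref{sec:prelim}. Given $k$ and a set $P$ of $n$ points in $\R^d$, we can compute a cover of $P$ by at most $(1+18\eta)k$ balls of radius at most $(2-\eps/2)\OPT_k(P)$. For fixed $\eta$, the expected running time is polynomial in $n$ and $d$.
\end{theorem}
\begin{proof}
We may assume $n>k$. Put $\gamma=\eps/4$. For each nonempty subset of $P$ of at most the size allowed by Lemma~\ref{lem:coreset}, compute the center of its smallest enclosing ball. This gives a set $\mathcal C$ of $n^{O(1/\eps)}$ candidates. Let $R$ be the least distance between a point of $P$ and a candidate for which the linear system
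\[
x\ge0,\qquad\sum_{c\in\mathcal C}x_c\le k,\qquad\sum_{c\in\mathcal C\cap B(p,R)}x_c\ge1\quad(p\in P)
\]
is feasible. Applying Lemma~\ref{lem:coreset} to each optimal cluster shows that $R\le(1+\gamma)\OPT_k(P)$. Also $R>0$, because $n>k$.

After scaling space by $1/R$, a feasible $x$ is a fractional cover of weight at most $k$. Theorem~\ref{thm:rounding} yields at most $(1+18\eta)k$ balls. In the original scale their radius is
\[
(2-\eps)R\le(2-\eps)(1+\eps/4)\OPT_k(P)\le(2-\eps/2)\OPT_k(P).\qedhere
\]
\end{proof}

Theorems~\ref{thm:intro-main} and~\ref{thm:intro-rounding} follow by renaming $\eta$ and $\eps$.

\begin{corollary}\label{cor:outliers}
For every $\eta>0$ there are an $\eps>0$ and a randomized polynomial time algorithm that covers at least $(1-\eta)|P|$ points of $P$ by at most $k$ balls of radius $(2-\eps)\OPT_k(P)$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:intro-main} and assign each point to one ball that contains it. If there are more than $k$ balls, keep the $k$ with the most points. They account for at least $|P|/(1+\eta)$ points.
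\end{proof}

\section{Barriers to Extending the Algorithm}\label{sec:barriers}

Both barriers below use standard constructions. We include them to show which parts of our theorems cannot be strengthened.

\subsection{Non-Euclidean Barrier}

The embedding of edges in the next proof is the one used for $k$-means in \cite{ACKS15}.

\begin{theorem}\label{thm:l1}
There is an $\eta_0>0$ such that, given $k$ and a pointset $P$ in the $\ell_1$-metric, it is \NP-hard to distinguish between the following two cases:
\begin{itemize}
\item \textbf{\textup{Completeness:}} $P$ can be covered by $k$ balls of radius 1.
\item \textbf{\textup{Soundness:}} $P$ cannot be covered by $(1+\eta_0)k$ balls of radius less than 2.
\end{itemize}
The same holds in the $\ell_\infty$-metric.
\end{theorem}
\begin{proof}
There is a $\beta>1$ such that, given an integer $t$ and a graph $(V,E)$ of maximum degree 3, it is \NP-hard to distinguish whether its minimum vertex cover has size at most $t$ or greater than $\beta t$ \cite{AK00}. We may assume $|E|\le3t$, since otherwise the first case is impossible.

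Subdivide every edge twice. The resulting graph is triangle-free, and its minimum vertex cover is larger by exactly $|E|$. Put $k=t+|E|\le4t$ and $\eta_0=(\beta-1)/4$. The new minimum is either at most $k$ or greater than $(1+\eta_0)k$.

Let $P$ consist of the vectors $\mathbf e_u+\mathbf e_v$ for the edges $uv$ of the new graph. A vertex cover gives a cover of $P$ by unit $\ell_1$-balls centered at basis vectors. Conversely, disjoint edges give points at distance 4. A ball of radius less than 2 thus contains only pairwise intersecting edges, and in a triangle-free graph these have a common vertex. So a cover by such balls gives a vertex cover that is no larger.

For $\ell_\infty$, embed the finite metric space formed by $P$ and the basis vectors isometrically, by mapping each point to its vector of distances to all the points. Both arguments still apply.
\end{proof}

\subsection{Odd Cycle Barrier}

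\begin{theorem}\label{thm:polygon}
For every odd $N\ge5$ there is a planar pointset with a fractional cover of weight $K=N/2$ such that every cover by balls of radius less than $2-\pi^2/N^2$ uses at least $(1+1/N)K$ balls.
\end{theorem}
\begin{proof}
Take the vertices of a regular $N$-gon with side length 2, and put mass $1/2$ at the midpoint of each side. Any three vertices include two nonadjacent ones, whose distance is at least $4\cos(\pi/N)\ge4-2\pi^2/N^2$. So each ball covers at most two vertices, and $(N+1)/2$ balls are needed.
\end{proof}

Taking $N$ to be the largest odd integer below $1/\eta$ shows that Theorem~\ref{thm:intro-rounding} can hold only with $\eps=O(\eta^2)$. Distant copies of the polygon show that this remains true for arbitrarily large $K$.

\end{document}
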